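\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Diffusion Past the Energy of $L_2$ for Most Initial Conditions, and Collisions, in the Planetary Problem with Three or More Planets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the planar Newtonian problem of a star and $n\ge3$ light planets with arbitrary mass ratios, on nearly circular orbits separated by any fixed number of Hill radii. Two such planets never meet if the necks at their libration points are closed. We prove that for three or more planets this barrier fails for Lebesgue-most initial conditions. With probability tending to one as the masses tend to zero, some pair diffuses out of the Hill stable region. For three planets we show that two of the orbits come close to touching. We also prove that, for all sufficiently wide spacings, planets of any fixed density collide with probability bounded away from zero. The proofs use no computer assistance.
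\end{abstract}

\section{Introduction}

In the circular restricted three body problem, the Jacobi integral keeps a comet away from Jupiter until its energy exceeds that of the libration points. At this energy the Lyapunov orbits are born, and their invariant manifolds govern the passage through the necks of Hill's region \cite{Co}. Capi\'nski \cite{Ca} proved that such manifolds intersect transversally in the Jupiter-Sun system. He proposed this as a first step towards showing that the energy diffuses in realistic models, where it is not conserved.

Diffusion has since been established in the elliptic restricted problem \cite{CG1,GPS}, in the full three body problem \cite{CG2} and in the planetary four body problem \cite{CFG}. These works construct special orbits. Convergence to a stochastic process is obtained in \cite{CG1} and, under numerically verified hypotheses, in \cite{GKMR}, for measures singular with respect to volume. It is conjectured in \cite{GKMR} that in the asteroid belt the diffusing set is not small. We know of no result which proves instability for a definite proportion of nearly circular planetary systems. For a fixed spacing of the orbits the known results on measure go the other way, and give quasiperiodic motions \cite{Ar,Fe}.

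The natural unit of spacing is the mutual Hill radius, which is the distance to the libration points. Two planets on circular orbits more than $2\sqrt3$ Hill radii apart can never have a close encounter \cite{MB,Gl}. Chambers, Wetherill and Boss \cite{CWB} found numerically that three or more planets are unstable for all spacings up to ten Hill radii, and suggested that this persists for wider spacings. Heuristic explanations are based on overlap of resonances \cite{Wi,Qu,PPDJ}.

In this paper we prove such an instability in the limit of small masses. We show that, whatever the spacing in Hill radii, the stability condition of some pair is broken with probability tending to one. This is our first main result, Theorem \ref{th:1}. We then show that for wide spacings a proportion of initial conditions, bounded below independently of the masses, leads to a physical collision. This is the second main result, Theorem \ref{th:2}. We do not prove that the probability of collision tends to one.

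The description of a conjunction by Hill's problem is classical \cite{HP}, and maps built from successive conjunctions are used in astronomy \cite{DQT}. We prove that the phases of successive conjunctions may be treated as random. For this we adapt Dolgopyat's standard pairs \cite{Do}, which were applied to the standard map in \cite{BDZ}, and the convex fronts of the theory of hard balls \cite{SC}. The main difficulty is that Hill's scattering cannot be computed near the critical energy, so it might have invariant curves which block the diffusion. We overcome this by showing that the conjunctions of different pairs force every invariant set to be invariant under the unitary group $U(n-1)$. After that a single explicit integral suffices.

Section \ref{sec:pre} contains preliminaries and section \ref{sec:out} states the results. In section \ref{sec:hill} we study Hill's scattering. In section \ref{sec:rand} we compare the planets with a Markov process. The main results are proved in sections \ref{sec:loss} and \ref{sec:coll}. Closing remarks and an appendix follow.

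\section{Preliminaries}\label{sec:pre}

\subsection{The Planetary Problem}

Fix $m_1,\dots,m_n>0$. A star of mass $1$ is orbited by planets of masses $\eps^3m_j$, whose heliocentric positions $q_j\in\mathbb C$ satisfy
\begin{equation}\label{eq:N}
\ddot q_j=-\frac{q_j}{|q_j|^3}+\eps^3\sum_{k\ne j}m_k\frac{q_k-q_j}{|q_k-q_j|^3}-\eps^3\sum_{k}m_k\frac{q_k}{|q_k|^3}.
\end{equation}
We use the osculating elements defined by the first term. Planet $j$ has semimajor axis $1+\eps b_j$, eccentricity vector $\eps z_j\in\mathbb C$ and mean longitude $t+\lambda_j$. The state is
\[
X=(\lambda,b,z)\in\mathbb T^n\times\mathbb R^n\times\mathbb C^n .
\]
With $w_j=\bar z_je^{i(t+\lambda_j)}$ we have
\begin{equation}\label{eq:q}
q_j=e^{i(t+\lambda_j)}\left(1+\eps(b_j-\re w_j+2i\im w_j)+O(\eps^2)\right).
\end{equation}
Write the last two terms of (\ref{eq:N}) as $\eps e^{i(t+\lambda_j)}(F^x_j+iF^y_j)$. Gauss's equations read
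\begin{equation}\label{eq:G}
\begin{aligned}
\dot b_j&=2F_j^y+O(\eps|F_j|),\\
\dot z_j&=e^{i(t+\lambda_j)}(2F_j^y-iF_j^x)+O(\eps|F_j|),\\
\dot\lambda_j&=-\eps\left(\tfrac32b_j+2F_j^x\right)+O(\eps^2+\eps^2|F_j|).
\end{aligned}
\end{equation}
All terms are analytic and $2\pi$-periodic in $t$, and the estimates hold in complex neighborhoods of compact sets. The flow preserves $dq\,d\dot q$, which is proportional to $(1+O(\eps))\,dX$.

\subsection{Hill's Problem}

Hill's equations with mass $\kappa$ and time $s$ are
\[
\ddot x-2\dot y=3x+F^x,\qquad \ddot y+2\dot x=F^y,\qquad (F^x,F^y)=-\kappa(x,y)/r^3,
\]
where $r^2=x^2+y^2$. The linear change $x=b-\re w$, $y=Y+2\im w$, $\dot x=\im w$, $\dot y=-\frac32b+2\re w$ turns them into
\begin{equation}\label{eq:H}
\dot Y=-\tfrac32b-2F^x,\qquad \dot b=2F^y,\qquad \dot w=iw+2F^y+iF^x .
\end{equation}
This flow preserves volume and is reversed by $(Y,w)\mapsto(-Y,\bar w)$. Its Jacobi integral is
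\begin{equation}\label{eq:J}
3x^2+\frac{2\kappa}r-\dot x^2-\dot y^2=\Gamma(b,w)+\frac{2\kappa}r,\qquad \Gamma(b,w):=\tfrac34b^2-|w|^2 .
\end{equation}
The libration points are $(\pm h,0)$, where $h=(\kappa/3)^{1/3}$ is the Hill radius. The integral equals $9h^2$ there. We call $(b,w)$ \emph{Hill stable} if
\begin{equation}\label{eq:HS}
b>\tfrac2{\sqrt3}\sqrt{|w|^2+9h^2},
\end{equation}
that is, if $b>0$ and $\Gamma>9h^2$. For $w=0$ this is the condition $b>2\sqrt3h$.

\subsection{Hopf Decomposition}

We shall use the following classical result.

\begin{theorem}[{\cite[Chapters II, VII]{Fo}}]\label{th:Hopf}
Let $\nu$ be a $\sigma$-finite measure and let $Q$ be a sub-Markov kernel with $\nu Q\le\nu$. Let $Q^*$ be its adjoint. There is a measurable set $\mathcal C$ such that $Q1_{\mathcal C}=Q^*1_{\mathcal C}=1_{\mathcal C}$, and $\sum_kQ^kg<\infty$ a.e.\ outside $\mathcal C$ for every nonnegative $g\in L^1(\nu)$.
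\end{theorem}

\subsection{Notations}

For $i<j$ we write $b_{ij}=b_j-b_i$, and similarly $z_{ij}$ and $\lambda_{ij}$. We put
\[
\kappa_{ij}=m_i+m_j,\quad \mu_{ij}=\frac{m_im_j}{\kappa_{ij}},\quad h_{ij}=\left(\frac{\kappa_{ij}}3\right)^{1/3},\quad \Gamma_{ij}=\Gamma(b_{ij},z_{ij}).
\]
We use the scalar product $\langle a,a'\rangle=\sum m_j\re(a_j\bar a_j')$ and its norm. The barycenters of $b,z$ are $b^c,z^c$, and $b^\circ,z^\circ$ are the deviations from them. The vector $d_{ij}\in\mathbb R^n$ has entry $-1/m_i$ at place $i$, entry $1/m_j$ at place $j$, and zeros elsewhere. A \emph{conjunction} is an equality $\lambda_i=\lambda_j$. The symbol $\asymp$ means comparable up to constants.

\section{Outline of Results}\label{sec:out}

Let $\mathcal H$ be the set of $(b,z)$ for which each adjacent pair $(b_{j,j+1},z_{j,j+1})$ satisfies (\ref{eq:HS}) with $h=h_{j,j+1}$. All other pairs are then Hill stable too. Indeed, $\Gamma$ is a Lorentzian form, so $\sqrt{\Gamma_{ik}}\ge\sqrt{\Gamma_{ij}}+\sqrt{\Gamma_{jk}}$, while $h_{ik}\le h_{ij}+h_{jk}$.

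We draw $X(0)$ from a probability density $f$ which does not depend on $\eps$. For an open set $O$, let $p_\eps(O,\tau)$ be the probability that, at some time $0\le t<\tau/\eps$, we have $(b,z)\in O$ and all mutual distances exceed $\sqrt\eps$. The last requirement rules out temporary changes of the elements during a conjunction.

\begin{theorem}[First main result]\label{th:1}
Let $n\ge3$, let $m_1,\dots,m_n>0$ be arbitrary, and let $f$ be any probability density on $\mathbb T^n\times\mathcal H$. Then
\[
\lim_{\tau\to\infty}\ \liminf_{\eps\to0}\ p_\eps(O,\tau)=1
\]
in each of the following cases.
\begin{enumerate}
\item[(i)] $O$ is the set where some adjacent pair satisfies
\begin{equation}\label{eq:viol}
b_{ij}<\tfrac2{\sqrt3}\sqrt{|z_{ij}|^2+9h_{ij}^2}.
\end{equation}
\item[(ii)] $n=3$, and $O$ is the set where some pair satisfies both (\ref{eq:viol}) and
\[
b_{ij}-|z_{ij}|<\max(B,\alpha b_{ij}).
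\]
Here $\alpha\in(0,\frac1{10})$ is arbitrary, and $B$ depends only on $\alpha$ and the $m_j$.
\end{enumerate}
\end{theorem}

To leading order, $\eps(b_{ij}-|z_{ij}|)$ is the distance between two non-crossing ellipses. The density $f$ may be concentrated arbitrarily close to circular orbits of any spacing, and $B$ does not depend on that spacing.

\begin{theorem}[Second main result]\label{th:2}
Let $n\ge3$, $m_1,\dots,m_n>0$ and $\beta_1<\dots<\beta_n$. There is $\Delta_0$ with the following property. Let $\Delta\ge\Delta_0$, and let $f$ be any probability density supported where $|b_j-\Delta\beta_j|\le1$ and $|z_j|\le1$ for all $j$. For every $\rho>0$ there are $p,\tau>0$ such that, for all small $\eps$, with probability at least $p$ two planets come within distance $\rho\eps$ of each other before time $\tau/\eps$.
\end{theorem}

A planet of fixed density has radius proportional to $\eps$, so Theorem \ref{th:2} describes physical collisions. Both theorems fail for $n=2$, by \cite{MB,Gl}.

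\section{Scattering in Hill's Problem}\label{sec:hill}

\subsection{The Scattering Kernel}

Start a solution of (\ref{eq:H}) at $Y=Y_0$, with $(b,w)$ in a small complex neighborhood of a compact subset of $\{b>0\}$. For large $Y_0$, a continuity argument gives $F=O((Y_0+|s|)^{-2})$ for $s\le0$. Hence the limit
\[
v^-=(b^-,w^-)=\lim_{s\to-\infty}(b(s),w(s)e^{-is})
\]
exists and is holomorphic in $(b,w)$. By Cauchy estimates it is $O(1/Y_0)$-close to the identity in $C^1$. We call a solution \emph{incoming} if it has such a limit with $b^->0$ and $Y\to+\infty$. We call it \emph{regular} if in addition it has no collision and has an analogous limit $v^+$ as $s\to+\infty$, with $b^+>0$ and $Y\to-\infty$.

Regular solutions form an open set, on which $v^\pm$ are analytic submersions and $\Gamma(v^-)=\Gamma(v^+)=:\Gamma$. A time shift rotates $w^-$ and $w^+$ by the same angle. Thus
\[
e^\pm=|w^\pm|,\qquad\Theta=\arg w^+-\arg w^-
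\]
are functions on the three dimensional space of regular \emph{orbits}, that is, of solutions modulo time shifts.

Locally in $v=v^-$, incoming solutions are parameterized by $v$ and the time $\theta\in\mathbb R$ of their first crossing of $\{Y=Y_0\}$. In these coordinates the invariant volume is
\begin{equation}\label{eq:vol}
\tfrac32b^-\,P(v,\theta)\,dv\,d\theta,
\end{equation}
with $P$ positive, analytic and $2\pi$-periodic in $\theta$. The mean of $P$ over $\theta$ does not depend on $Y_0$, since it describes the image under $v^-$ of the volume of solutions modulo shifts by $2\pi$. As $P\to1$ for $Y_0\to\infty$, this mean is $1$.

To \emph{scatter} $v$ means to draw $\theta$ from $P\,d\theta/2\pi$ and, if the solution is regular, to replace $v$ by $v^+$. This rule does not depend on $Y_0$. By (\ref{eq:vol}) and its mirror image for $v^+$, scattering sends the measure $b\,dv$ to a measure which is at most $b\,dv$.

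\begin{lemma}\label{lem:closed}
If $v^-$ is Hill stable, then the solution is regular.
\end{lemma}

\begin{proof}
On the circle $r=h$ we have $3x^2+2\kappa/r\le9h^2<\Gamma(v^-)$, so $r>h$ for all time. Then $3x^2\ge\Gamma(v^-)-6h^2$. Since $x$ is initially positive, $x\ge x_0>h$. Also $\frac34b^2>|w|^2$ by (\ref{eq:J}), so $r\ge b-|w|\ge b/8$. Hence $\dot b=O(b^{-2})$, and $b,w=O(s^{1/3})$ as $s\to\infty$. Now
\[
\frac d{ds}(\dot x-2y)=x\left(3-\kappa r^{-3}\right)\ge c>0,
\]
so $y\to-\infty$ at least linearly. Thus $F$ is integrable and $v^+$ exists. It is Hill stable, by conservation of (\ref{eq:J}).
\end{proof}

The solutions from Lemma \ref{lem:closed} form a connected set. Let $\mathcal W$ be the component of the set of regular solutions which contains them. It is invariant under time shifts and under reversal.

\begin{lemma}\label{lem:far}
There is $c_0\in(0,\frac12)$, and for each $\alpha\in(0,\frac1{10})$ there is $B\ge6h$, such that the following holds for incoming data $v=(b,w)$ with $b>B$.
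\begin{enumerate}
\item[(a)] If $|w|\le(1-\alpha)b$, then all solutions lie in $\mathcal W$, and $|v^+-v|=O(b^{-2})$. The expectation of $b^+-b$ is $O(b^{-5})$.
\item[(b)] If $|w|\le c_0b$, then $|w^+-w|\asymp b^{-2}$, and $w^+-w$ takes every direction as $\theta$ varies.
\item[(c)] If $c_0b\le|w|\le2b$, then some solution in $\mathcal W$ has $b^+=b$ and $e^+=|w|$.
\item[(d)] If $2b\le|w|\le3b$, then some solution ends in a collision.
\end{enumerate}
\end{lemma}

\begin{proof}
Dividing lengths by $b$, we may take $b=1$ and replace $\kappa$ by the small number $k=\kappa/b^3$. Consider a compact family of free solutions ($k=0$) which have $Y(0)=0$ and avoid the origin. With the same initial values and small $k$, the force is $O(k(1+|s|)^{-2})$. The position differs from the free one by $O(k(1+|s|))$. So these solutions are regular, and $v^\pm$ are $O(k)$-close to the identity in $C^1$ on $\{Y=0\}$. Moreover
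\begin{equation}\label{eq:born}
v^+-v^-=\int_{\mathbb R}\left(2F^y,\ e^{-is}(2F^y+iF^x)\right)ds+O(k^2),
\end{equation}
where the integral is taken along the free solution.

(a) All free solutions have $x\ge\alpha$, so the above applies. We may use $\{Y=0\}$ to define $\theta$, and then $P=1+O(k)$. Up to a constant, the mean of the first integral in (\ref{eq:born}) is
\[
\int_0^{2\pi}\!\!\int_{\mathbb R}F^y\left(1-|w|\cos\varphi,\ -\tfrac32s+2|w|\sin\varphi\right)ds\,d\varphi .
\]
It vanishes, since $F^y$ is odd in $y$. Undoing the scaling gives the estimates. The family is connected to $w=0$, so it lies in $\mathcal W$.

(b) For $w=0$ and $\theta=0$ the second integral is the classical one \cite{HP},
\begin{equation}\label{eq:bessel}
-ik\int_{\mathbb R}\frac{3s\sin s+\cos s}{(1+9s^2/4)^{3/2}}\,ds=-\tfrac89ik\left(2K_0(\tfrac23)+K_1(\tfrac23)\right)\neq0,
\end{equation}
where $K_0,K_1>0$ are the modified Bessel functions. In general $w^+-w$ equals this number times $e^{-i\theta}$, plus $O(k|w|+k^2)$. For small $|w|$ and $k$ it winds around zero.

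(c) Consider the free solution $x=b+e\cos s$, $y=-\frac32bs-2e\sin s$. If $0\le e\le2.2b$, then $y\ne0$ for $s\ne0$, so it avoids the origin. The perturbed solution through $(Y,b,w)=(0,b,-e)$ lies in $\mathcal W$. It is symmetric, so $b^+=b^-$ and $e^+=e^-$. The map $(b,e)\mapsto(b^-,e^-)$ is close to the identity, hence covers the required range. A time shift adjusts $\arg w^-$.

(d) The free orbits with given $b,|w|$ are the $y$-translates of one of them. Take one which hits the origin, and consider the first hit. There $\dot x\ne0$, so nearby translates pass the origin on opposite sides. Fix a small disc about the origin and a short arc of such translates. For small $k$ this gives an arc of true solutions with data $v$, all of which enter the disc transversally.

In the disc the speed $V$ satisfies $V^2\ge3+2k/r$ by (\ref{eq:J}), so
\[
\tfrac12\tfrac{d^2}{ds^2}r^2\ge V^2-2rV-k/r>0 .
\]
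If none of the solutions collides, then each has a unique nondegenerate minimum of $r$ during this passage. At that point $x\dot y-y\dot x$ is nonzero and depends continuously on the solution. But it has opposite signs at the two ends of the arc, a contradiction. The bound on $k$ is uniform in $w$ by compactness.
\end{proof}

\subsection{Functions Invariant under Scattering}

We call a regular solution \emph{expanding} if $\partial_\theta b^+\ne0$. Near an expanding orbit, $(\Gamma,e^-,e^+)$ are coordinates on the space of orbits.

\begin{lemma}\label{lem:gen}
Almost every solution in $\mathcal W$ is expanding and satisfies
\begin{equation}\label{eq:D}
\partial^2\Theta/\partial e^-\partial e^+\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
Both conditions express the nonvanishing of a real meromorphic function on the connected set $\mathcal W$. It is therefore enough to find one solution which satisfies them.

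Fix a large $\Gamma$. Parameterize the orbits with small $e^-$ by $w^-=e^-e^{i\varphi}$, normalizing time by $Y(0)=0$. The map $w^-\mapsto w^+$ is a local diffeomorphism, and $w^+(0)\ne0$ by (\ref{eq:bessel}). So the level curve of $e^+$ through $w^-=0$ is smooth and crosses the small circles $\{e^-=\text{const}\}$ transversally. Its points near $0$, other than $0$, are thus expanding. Along this curve
\[
\frac{\partial\Theta}{\partial e^+}=\frac{\partial_\varphi\Theta}{\partial_\varphi e^+}.
\]
As $e^-\to0$ the numerator tends to $-1$ and the denominator to $0$. The quotient is not constant, which gives (\ref{eq:D}) at some point.
\end{proof}

Let $\mathcal G$ be the union of the Hill stable set with $\{b>B,\ |w|<(1-\alpha)b\}$. Let $Z$ be the set of $b>2\sqrt3h$ for which the orbit with $v^-=(b,0)$ has $e^+=0$. By analyticity and (\ref{eq:bessel}), $Z$ has no accumulation point in $(2\sqrt3h,\infty)$.

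\begin{lemma}\label{lem:rigid}
Let $g^\pm(b,w)$ be bounded measurable functions such that $g^-(v^-)=g^+(v^+)$ a.e.\ on $\mathcal W$. Then, a.e.\ on $\mathcal G$, the two functions coincide and do not depend on $\arg w$. Moreover, if $b>2\sqrt3h$ and $b\notin Z$, then near $(b,0)$ they depend only on $\Gamma$.
\end{lemma}

\begin{proof}
We fix a typical $\Gamma$. Let $a_l^\pm(e)$ be the Fourier coefficients of $g^\pm$ in $\arg w$. Applying time shifts we obtain, for a.e.\ orbit,
\[
a_l^-(e^-)=a_l^+(e^+)\,e^{il\Theta}.
\]
Take a small rectangle in the coordinates $(e^-,e^+)$ around an expanding orbit. The functions $a_0^\pm$ and $|a_l^\pm|$ must be constant on its sides. If $l\ne0$ and $|a^\pm_l|\ne0$, then $e^{il\Theta}$ is a function of $e^-$ times a function of $e^+$. This is impossible where (\ref{eq:D}) holds. By Lemma \ref{lem:gen}, on $\mathcal G$ we have $g^\pm=a_0^\pm$, and these functions are constant near a.e.\ radius.

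If $\Gamma\le9h^2$, then points of $\mathcal G$ have $|w|\ge b/2$, and Lemma \ref{lem:far}(c) gives an orbit with $e^+=e^-$. Using orbits near it we get $a_0^-=a_0^+$.

Let $\Gamma>9h^2$. By Lemma \ref{lem:closed} and reversibility, the orbits with this $\Gamma$ form a plane. It is exhausted by the discs $\{e^-\le e\}$, and also by the discs $\{e^+\le e\}$. For equal $e$ the two discs have equal flux area, by (\ref{eq:vol}). Call $e>0$ a \emph{barrier} if $e^+$ is constant on the circle $\{e^-=e\}$. This circle is then a level curve of both functions, and comparing the enclosed areas gives $e^+=e$. So the definition is symmetric in $\pm$.

By analyticity and Lemma \ref{lem:gen}, for typical $\Gamma$ the barriers have no finite accumulation point. Every other circle contains an expanding orbit. Hence $a_0^-$, and by reversal $a_0^+$, is constant on each interval complementary to the barriers. Such an interval has the same preimage under $e^-$ and under $e^+$, so the two constants agree. Finally, near $(b,0)$ with $b\notin Z$ we have $e^+>e^-$, so there are no barriers there.
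\end{proof}

\section{Random Phases at Conjunctions}\label{sec:rand}

\subsection{The Limit Process}

We define a Markov process in the slow time $\tau=\eps t$. Between conjunctions it follows the \emph{free flow} $d\lambda/d\tau=-\frac32b$, with $b,z$ constant. At a conjunction of $i<j$ we scatter
\[
v=(b_{ij},\ \bar z_{ij}e^{i\lambda_i})
\]
with $\kappa=\kappa_{ij}$. We keep $\lambda$, the barycenters of $b$ and $z$ over the pair, and the elements of the other planets. The process is stopped if two conjunctions coincide, if $b_{ij}\le0$, or if the drawn solution is not expanding. It conserves $b^c$, $z^c$ and
\begin{equation}\label{eq:C}
C=\tfrac34\|b^\circ\|^2-\|z^\circ\|^2=\frac{\sum_{i<j}m_im_j\Gamma_{ij}}{\sum_jm_j}.
\end{equation}

Let $\hat\lambda$ denote a point of the wall $\{\lambda_i=\lambda_j\}$. Let $\nu$ be the flux measure $\frac32b_{ij}\,d\hat\lambda\,db\,dz$ on the union of the walls. Free flight from wall to wall preserves flux, and scattering does not increase it. So if the initial state has a density, then the state at each conjunction has a density with respect to $\nu$. By Lemma \ref{lem:gen}, the process is then almost surely not stopped as long as the drawn solutions lie in $\mathcal W$.

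\subsection{Comparison with Newton's Equations}

Near a conjunction of $i<j$ we use the coordinates $\xi=(Y,\hat\lambda,b,z)$. Here $Y=\lambda_{ij}/\eps$, and $\hat\lambda$ is $\lambda$ with $\lambda_j$ replaced by $\lambda_i$. A point $\xi$ determines the solution of (\ref{eq:H}) with initial value $(Y,b_{ij},\bar z_{ij}e^{i\lambda_i})$. Its limits determine $n$-planet elements $b^\pm(\xi),z^\pm(\xi)$, by the same rule as in the process. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:approx}
(a) Suppose that the free motion of $X_0$ has no conjunction for $0\le\tau\le\tau_1$. Then near $X_0$ the flow of (\ref{eq:N}) from $t$ to $t+\tau/\eps$ is $O(\eps)$-close in $C^1$ to the free flow, uniformly in $t$ and $\tau$.

(b) Let $\mathcal B$ be a compact set of points $\xi$ with no other conjunction, whose Hill solutions are incoming. Start (\ref{eq:N}) from $\xi$ at a time $t_0\in2\pi\mathbb Z$, and let $\Psi^\pm_\eps(\xi)$ be the state at time $t_0\pm\delta/\eps$. On compact intervals of $s=t-t_0$ without collision, the motion of the pair converges to the Hill solution. For small $\delta>0$,
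\[
\Psi_\eps^\pm\to\Psi^\pm=(\hat\lambda\mp\tfrac32\delta b^\pm,\ b^\pm,\ z^\pm)\quad\text{in }C^1 .
\]
For the sign $-$ this holds near $\mathcal B$. For the sign $+$ it holds near any fixed compact subset of $\mathcal B$ with regular Hill solutions. Also $Y\ge c|s|$ for $-\delta/\eps\le s\le-s_0$, with $c,s_0$ independent of $\eps$.
\end{lemma}

Fix an open set $O$ and a number $\rho\ge0$. A solution of (\ref{eq:N}) \emph{succeeds} when $(b,z)\in O$ with all mutual distances above $\sqrt\eps$, or when a mutual distance is below $\rho\eps$. The process \emph{succeeds} when $(b,z)\in O$, or when it draws a Hill solution which reaches $r<\rho$.

\begin{proposition}\label{prop:comp}
For every initial density and every $\tau$,
\[
\liminf_{\eps\to0}\mathbb P(\text{(\ref{eq:N}) succeeds before }\tau/\eps)\ge\mathbb P(\text{the process succeeds before }\tau).
\]
\end{proposition}

\begin{proof}
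A \emph{front} is a $C^1$ graph $(b,z)=\gamma(\lambda)$, over an open set $U$ without conjunctions, whose tangent vectors $(\lambda',b',z')$ satisfy $\langle\lambda',b'\rangle\le0$. This inequality is preserved by the free flow. It implies that
\begin{equation}\label{eq:cone}
\|\lambda'-\tfrac32\sigma b'\|^2\ge\|\lambda'\|^2+\tfrac94\sigma^2\|b'\|^2\qquad\text{for }\sigma\ge0 .
\end{equation}
So the free image of a front at time $\sigma$ is locally a graph $\gamma^\sigma$. Let $\varrho^\sigma$ be the density of the image of $d\lambda$ on it.

Let $u_k(X,\tau)$ be the probability that the process, started at $X$, succeeds before time $\tau$ using at most $k$ conjunctions. We shall prove the following claim by induction on $k$.

\emph{Let $\eps\to0$ along a sequence, let $\gamma_\eps\to\gamma$ in $C^1_{loc}$, where $\gamma$ is a front, and let $t_\eps$ be arbitrary. Let $\chi_\eps(\lambda)$ be the indicator of success before $t_\eps+\tau/\eps$ for the solution which starts at time $t_\eps$ from $(\lambda,\gamma_\eps(\lambda))$. Then every weak$^*$ limit of $\chi_\eps$ is a.e.\ at least $u_k((\lambda,\gamma(\lambda)),\tau)$.}

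The proposition follows by taking constant fronts, applying Fatou's lemma in $(b,z)$, and letting $k\to\infty$. For $k=0$ the claim holds because $O$ is open. For the same reason, in the inductive step we may ignore the points of the front which lie in $O$.

\emph{Localization.} Take a point of the front whose first conjunction occurs before $\tau$ and involves a single pair $i<j$, with $b_{ij}>0$. Use $(\hat\lambda,b^-,z^-,\theta)$ as coordinates for $\xi$. Let $\mathcal B$ be the product of a small closed neighborhood of the state at this conjunction with finitely many closed intervals of $\theta$. We require that the union of the intervals injects into $\mathbb R/2\pi\mathbb Z$. We also require that, on each interval, either all solutions are expanding or all of them reach $r<\rho$. In the latter case we add a multiple of $2\pi$ to $\theta$, so that this happens after $s=0$.

Choose a small $\delta$ from Lemma \ref{lem:approx}. Then choose a small open set $U'\subset U$ on which the time of the conjunction varies by less than $\delta$. We shall bound $\int_{U'}\chi_\eps$ from below by the contribution of these values of $\theta$ to $\int_{U'}u_k$. Countably many choices of $\mathcal B$ exhaust $u_k$, so this will prove the claim.

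\emph{The measure at a conjunction.} Let $t_0\in2\pi\mathbb Z$ depend on $\eps$, with $\eps(t_0-t_\eps)\to\sigma$, a conjunction time of $U'$. By Lemma \ref{lem:approx}(a), at time $t_0-\delta/\eps$ the solutions from $U'$ form a graph which converges in $C^1$ to $\gamma^{\sigma-\delta}$. The density $\varrho_\eps$ on it converges as well. Write this graph as $\{G_\eps=0\}$, where $G_\eps$ is $(b,z)$ minus a function of $\lambda$. The transported measure is the Leray measure $\varrho_\eps\,dX/dG_\eps$.

The flow preserves $(1+O(\eps))\,dX$, and $dX=\eps\,d\xi$. Hence at time $t_0$ the measure is
\[
\eps(1+o(1))\,(\varrho_\eps\circ\Psi_\eps^-)\,\frac{d\xi}{d(G_\eps\circ\Psi_\eps^-)}\qquad\text{on }N_\eps=\{G_\eps\circ\Psi_\eps^-=0\}.
\]
The map $\Psi^-$ is the backward free flow applied to $(\hat\lambda,b^-,z^-)$, and the free flow preserves volume. Since $\gamma^\sigma$ is a graph, the limit equation is nondegenerate in $(b^-,z^-)$. Thus $N_\eps$ converges locally in $C^1$ to $N=\{(b^-,z^-)=\gamma^\sigma(\hat\lambda)\}$. By (\ref{eq:vol}), the measure divided by $\eps$ converges, with locally uniform convergence of densities, to
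\begin{equation}\label{eq:meas}
\tfrac32b_{ij}^-\,\varrho^\sigma(\hat\lambda)\,P\,d\hat\lambda\,d\theta .
\end{equation}

\emph{The new front.} On an expanding interval, consider a nonzero tangent vector $(\hat\lambda',\theta')$ of $N$. The difference $b^+-b^-$ is a multiple of $d_{ij}$, and $\langle\hat\lambda',d_{ij}\rangle=0$. Therefore
\[
\langle\hat\lambda',(b^+)'\rangle=\langle\hat\lambda',(b^-)'\rangle\le0 .
\]
Since $\partial_\theta b^+\ne0$, the vector $(\hat\lambda',(b^+)')$ is nonzero. By (\ref{eq:cone}), $\Psi^+$ maps small pieces of $N$ diffeomorphically onto fronts. The pieces of $\Psi_\eps^+(N_\eps)$ converge to them in $C^1$. By the inductive hypothesis, the lower limit of the successful mass, divided by $\eps$, is at least the integral of $u_{k-1}(\Psi^+,\tau-\sigma-\delta)$ against (\ref{eq:meas}). On an interval where $r<\rho$ is reached, the same holds with $1$ in place of $u_{k-1}$.

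\emph{Summation over $t_0$.} For small $\eps$ no solution is counted twice. Indeed, by the last statement of Lemma \ref{lem:approx}, two visits to $\mathcal B$ would be a bounded time apart. In the limit we would get two points of $\mathcal B$ related by a nonzero shift in $2\pi\mathbb Z$, which we have excluded.

The values of $\sigma$ are spaced by $2\pi\eps$. By Fatou's lemma, the lower limit of the total successful mass is at least the integral of the above bounds against $d\sigma/2\pi$. Now $\frac32b_{ij}^-\varrho^\sigma\,d\hat\lambda\,d\sigma$ is the image of $d\lambda$ under the map which gives the place and time of the conjunction, and $P\,d\theta/2\pi$ is the law of $\theta$. So this integral is the required contribution to $\int_{U'}u_k$.
\end{proof}

\section{Loss of Hill Stability}\label{sec:loss}

In case (i) of Theorem \ref{th:1} we put $\mathcal U=\mathcal H$. In case (ii) we let $\mathcal U$ be the set where every pair lies in its set $\mathcal G$, with a common $B$. We kill the process when it leaves $\mathcal U$. Until then all drawn solutions lie in $\mathcal W$, by Lemmas \ref{lem:closed} and \ref{lem:far}(a).

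The jumps of $b$ are uniformly bounded. This follows from Lemma \ref{lem:far}(a) if $b^-$ is large, and from the same lemma and reversibility if $b^+$ is large.

We restrict to $|b^c|,|z^c|,|C|\le A$, with $A$ arbitrary. Let $Q$ be the kernel which leads from the state just before a conjunction to the state just before the next one, both in $\mathcal U$. Then $\nu Q\le\nu$.

\subsection{No Escape to Infinity}

\begin{lemma}\label{lem:rec}
For $\nu$-a.e.\ initial state, the probability of staying in $\mathcal U$ forever with $\|b^\circ\|\to\infty$ is zero.
\end{lemma}

\begin{proof}
Let $\phi_R=\phi(\|b^\circ\|^2/R^2)$, where $\phi$ is a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $D_R$ be the expected change of $\phi_R$ in one scattering. It vanishes unless $\|b^\circ\|\asymp R$. We first show that
\begin{equation}\label{eq:DR}
\int_{\mathcal U}|D_R|\,d\nu\to0\qquad\text{as }R\to\infty .
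\end{equation}

In case (i), all $\Gamma_{ij}$ exceed $9h_{ij}^2$, so they are bounded by (\ref{eq:C}). The Lorentz products of the timelike vectors $v_{ij}=(b_{ij},z_{ij})$ are linear combinations of the $\Gamma_{ij}$. Hence, in the rest frame of any one of these vectors, all the others lie in a fixed bounded set. In particular all $b_{ij}\asymp R$, and $D_R=O(R^{-3})$ by Lemma \ref{lem:far}(a). For each $b_{12}$, the variable $z_{12}$ lies in an annulus of bounded area. Since Lorentz maps preserve volume, the other vectors range over a set of bounded volume. The support of $D_R$ thus has flux $O(R^2)$, which proves (\ref{eq:DR}).

In case (ii), consider a conjunction of a pair with $b_{ij}=a$. The change of $\|b^\circ\|^2$ equals the change of $\mu_{ij}b_{ij}^2$. By Lemma \ref{lem:far}(a) it has mean $O(a^{-4})$ and size $O(a^{-1})$. So
\[
D_R=O(a^{-4}R^{-2}+a^{-2}R^{-4}).
\]
The flux measure of the pair, integrated over $z_{ij}$, is $O(a^3)\,da$. Let $(\tilde b,\tilde z)$ be the elements of the third planet relative to the barycenter of the pair. For each $\tilde b=O(R)$, the bound on $C$ confines $\tilde z$ to a set of bounded area. The integral in (\ref{eq:DR}) is therefore $O(R^{-1}\log R)$.

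Now let $E=\{\|b^\circ\|\le R_0\}$, which has finite $\nu$-measure in $\mathcal U$. Start the chain from $\nu|_E$, and stop it when it returns to $E$, leaves $\mathcal U$ or reaches $\{\phi_R=0\}$. By induction from $\nu Q\le\nu$, the sum of its laws at all steps before stopping is at most $\nu$. For $R>R_0$ we have $\phi_R=1$ on $E$. Summing the increments of $\phi_R$, we see that the mass which reaches $\{\phi_R=0\}$ is at most $\int|D_R|\,d\nu$.

By (\ref{eq:DR}), the paths which leave $E$ for the last time at step $0$ and tend to infinity form a null set. Since $\nu Q^k\le\nu$, the same holds for a last visit at any step $k$. As $R_0$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:1}}

We shall show that the process a.s.\ leaves $\mathcal U$. The boundary of $\mathcal U$ is a null set, so the process then enters $O$. Proposition \ref{prop:comp} with $\rho=0$ will give the theorem.

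Suppose that the process survives forever with positive probability. By Lemma \ref{lem:rec}, it visits some set $E$ of finite measure infinitely often with positive probability. So $\sum Q^k1_E=\infty$ on a set of positive measure, and the set $\mathcal C$ from Theorem \ref{th:Hopf} is not null.

Put $H(X)=1$ if $(b,z)\in\mathcal U$ and the state just before the next conjunction lies in $\mathcal C$. Put $H(X)=0$ otherwise. This function is constant along free flights. Since $Q1_{\mathcal C}=1_{\mathcal C}$, it is a.s.\ preserved by scattering of states in $\mathcal U$. Since $Q^*1_{\mathcal C}=1_{\mathcal C}$, the whole flux into $\{H=1\}$ comes from $\mathcal C$. Hence $H$ is also a.s.\ preserved by regular scattering of states outside $\mathcal U$. We shall prove that $H=0$ a.e., which is a contradiction.

\emph{Step 1: unitary invariance.} On each wall we fix the variables which scattering does not change, and apply Lemma \ref{lem:rigid} to the values of $H$ on the two sides. If the pair is not in $\mathcal G$, both values are zero. So the two values agree a.e., and $H$ is invariant under the free flow across the walls. For a.e.\ $b$ this flow is ergodic on $\mathbb T^n$. Hence $H=H(b,z)$.

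By the same lemma, $H$ is invariant under rotation of $z_{ij}$ about the barycenter of the pair. These rotations are generated by $i\pi_{ij}$, where $\pi_{ij}$ is the orthogonal projection onto $\mathbb Cd_{ij}$.

Let $V_k$ be the complex span of $d_{12},\dots,d_{k,k+1}$. The next vector $d_{k+1,k+2}$ is neither in $V_k$ nor orthogonal to it. Bracket its generator with $i$ times the projection onto $V_k$. The result is a nonzero element of $\mathfrak u(V_{k+1})$ which is off-diagonal with respect to $V_k$. Its conjugates under $U(V_k)$ span all off-diagonal elements, and these generate $\mathfrak u(V_{k+1})$ together with $\mathfrak u(V_k)$. By induction the rotations generate the group $U(n-1)$ acting on $z^\circ$. This group is transitive on spheres. By (\ref{eq:C}), $H$ is a function of $b$, $z^c$ and $C$ only.

\emph{Step 2: boundedness.} If $H=1$, then almost all of the sphere $\{\|z^\circ\|=\text{const}\}$ lies in $\mathcal U$, where $|z_{ij}|<b_{ij}$. The maximum of $\mu_{ij}|z_{ij}|^2$ on the sphere is $\|z^\circ\|^2$. Thus
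\[
\|z^\circ\|^2\le\min(\mu_{12}b_{12}^2,\ \mu_{23}b_{23}^2).
\]
On the other hand $b_{13}^2\ge b_{12}^2+b_{23}^2$, and so
\[
\|b^\circ\|^2\ge\frac{m_1m_2b_{12}^2+m_2m_3b_{23}^2+m_1m_3b_{13}^2}{m_1+m_2+m_3}\ge\mu_{12}b_{12}^2+\mu_{23}b_{23}^2 .
\]
Hence $\|z^\circ\|^2\le\frac12\|b^\circ\|^2$, which gives $\|b^\circ\|^2\le4C$ on $\{H=1\}$.

\emph{Step 3: constancy in $b$.} Fix typical $b^c,z^c,C$. As a function of $b^\circ$, $H$ vanishes a.e.\ outside
\[
\Omega=\left\{b_{j,j+1}>2\sqrt3h_{j,j+1}\text{ for all }j,\quad\tfrac34\|b^\circ\|^2>C\right\}.
\]
This set is unbounded. It is also connected: dilate any two of its points by a large factor and join them by a segment.

Let $b^\circ\in\Omega$, and let $i<j$ be a pair for which $b_{ij}$ is not in the corresponding set $Z$. Since $n\ge3$, the sphere contains points with arbitrarily small $z_{ij}\ne0$. Near such a point we can vary $b_{ij}$ while keeping $\Gamma_{ij}$, the barycenters of the pair and the other planets fixed. This moves $b$ along $d_{ij}$ and preserves $C$. By the last statement of Lemma \ref{lem:rigid}, it preserves $H$. So the distributional derivative of $H$ along $d_{ij}$ vanishes near $b^\circ$.

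For $n\ge3$ the vectors $d_{ij}$ still span the space of $b^\circ$ when one of them is omitted. Therefore $H$ is locally constant in $\Omega$, except possibly where two different pairs have $b_{ij}\in Z$. This is a locally finite union of affine subspaces of codimension two, which does not disconnect $\Omega$. So $H$ is constant on $\Omega$, and by Step 2 the constant is zero. This proves Theorem \ref{th:1}.

\section{Collisions}\label{sec:coll}

In this section we prove Theorem \ref{th:2}. From every initial state we shall choose finitely many Hill solutions in $\mathcal W$, followed by one which reaches $r<\rho$. Each choice tolerates a small error, so it has positive conditional probability. Stopping has probability zero. Proposition \ref{prop:comp} with $O=\emptyset$ then gives the theorem.

\subsection{Following a Prescribed Path}

A conjunction of $i<j$ changes $(b,z)$ by $(Sd_{ij},Id_{ij})$, with $S\in\mathbb R$ and $I\in\mathbb C$. We call $I$ the \emph{impulse}. Suppose that $b_{ij}\asymp\Delta$ and $|z_{ij}|\le c_0b_{ij}$. By Lemma \ref{lem:far}(b), $|I|\asymp\Delta^{-2}$ and we may choose its direction. Conservation of $\Gamma_{ij}$ gives
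\begin{equation}\label{eq:S}
S=\frac{4\re(\bar z_{ij}I)}{3b_{ij}}+O(\Delta^{-5}).
\end{equation}

\begin{lemma}\label{lem:track}
Let $\Pi_{ij}(u)\in\mathbb C$ be piecewise linear, with $\Pi_{ij}(0)=0$. Let $(b,z)(u)$, for $u$ in a compact interval $[0,u_1]$, solve
\begin{equation}\label{eq:ode}
\frac{dz}{du}=\sum_{i<j}\Pi_{ij}'\,d_{ij},\qquad\frac{db}{du}=\sum_{i<j}\frac{4\re(\bar z_{ij}\Pi'_{ij})}{3b_{ij}}\,d_{ij},
\end{equation}
with $|z_{ij}|<c_0b_{ij}$ for all pairs. For large $\Delta$, from any state within $O(1)$ of $\Delta\cdot(b,z)(0)$, the impulses can be chosen so that the process stays within $O(1)$ of $\Delta\cdot(b,z)(u)$.
\end{lemma}

\begin{proof}
Put $u=c\tau/\Delta^2$ with a small $c>0$. Near the path, each pair meets at intervals $\asymp\Delta^{-1}$ of slow time. So there are $O(\Delta^3)$ conjunctions in total. Between two conjunctions of a pair, the target $\Delta\Pi_{ij}(u)$ moves by less than half of the smallest impulse. Aim each impulse so as to move the cumulative impulse of the pair towards this target. The difference between the two then stays $O(\Delta^{-2})$, which proves the claim for $z$.

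For $b$ we sum (\ref{eq:S}). The coefficients $z_{ij}/b_{ij}$ have total variation $O(1)$. After summation by parts, we can thus replace the impulses by the increments of the targets, with total error $O(\Delta^{-2})$. Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:2}}

We choose a small $\eta>0$, then $\zeta>0$ much smaller than $\eta$, and finally a large $\Delta$.

\emph{Bringing two orbits together.} Start (\ref{eq:ode}) from $(\beta,0)$. For $0\le u\le1$ take $\Pi'_{1n}=m_1\zeta$ and $\Pi'_{2n}=m_2\zeta$, with the other derivatives zero. At the end $b=\beta+O(\zeta^2)$, $z=O(\zeta)$, $z_{12}=0$, and $z_{1n}=z_{2n}=\zeta_1>0$.

Next take $\Pi'_{12}=\Pi'_{2n}=1$ and $\Pi'_{1n}=-1$. Since $d_{12}+d_{2n}=d_{1n}$, the vector $z$ stays constant, while
\[
m_1\frac{db_1}{du}=\frac{4\zeta_1}{3b_{1n}},\qquad
m_2\frac{db_2}{du}=-\frac{4\zeta_1}{3b_{2n}},\qquad
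m_n\frac{db_n}{du}=\frac{4\zeta_1}3\left(\frac1{b_{2n}}-\frac1{b_{1n}}\right)>0 .
\]
The norm $\|b\|$ is constant. So $b_{12}$ decreases at a rate bounded away from zero, and no other adjacent gap decreases. We stop when $b_{12}=\eta$. As $\zeta\ll\eta$, Lemma \ref{lem:track} applies to the whole path.

The process thus reaches a state with $b_{12}=\eta\Delta+O(1)$ and $z=O(\zeta\Delta)$. All other pairs have $b_{ij}\asymp\Delta$, with constants independent of $\eta$. We call them \emph{distant}.

\emph{Making the two orbits cross.} We now use the following rules.
\begin{itemize}
\item If a distant pair contains planet $1$ or planet $2$, aim the impulse so that $z_{12}$ is increased along its own direction. For the other distant pairs the choice is arbitrary.
\item For the pair $(1,2)$ with $|z_{12}|\le c_0b_{12}$, aim the impulse along $z_{12}$.
\item For the pair $(1,2)$ with $c_0b_{12}<|z_{12}|\le2b_{12}$, use Lemma \ref{lem:far}(c), which keeps $b_{12}$ and $|z_{12}|$.
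\end{itemize}
Then $|z_{12}|$ never decreases. Distant pairs meet at comparable rates, so a fixed proportion of their conjunctions increases $|z_{12}|$ by an amount $\asymp\Delta^{-2}$. Hence $O(\eta\Delta^3)$ distant conjunctions suffice to raise $|z_{12}|$ above $5\eta\Delta$.

During this time all $z_j$ are $O(\eta\Delta)$, because conjunctions of $(1,2)$ preserve the barycenter of that pair. So the distant pairs keep $|z_{ij}|\le c_0b_{ij}$. By (\ref{eq:S}), they change $b$ by $O(\eta^2\Delta)$ in total. The second rule increases $\frac34b_{12}^2$ by the same amount as $|z_{12}|^2$, which in total is at most $(c_0^2+o(1))\max b_{12}^2$. For small $\eta$, $b_{12}$ therefore stays between $\eta\Delta/2$ and $2\eta\Delta$.

Consequently there is a first conjunction of $(1,2)$ with $|z_{12}|>2b_{12}$. Between two conjunctions of this pair the elements change by $o(\Delta)$, so also $|z_{12}|<3b_{12}$. By Lemma \ref{lem:far}(d), some Hill solution with these data collides. For every $\rho>0$, an open set of values of $\theta$ then reaches $r<\rho$. This proves Theorem \ref{th:2}.

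\section{Closing Remarks and Future Work}

We have shown that in a closely packed planetary system the Jacobi constants of the pairs diffuse for most initial conditions, and do so within $O(\eps^{-1})$ revolutions. The only smallness assumption is on the common scale of the masses. The changes of the elements are comparable to the spacing of the orbits, which is of order $\eps$. Our arguments give no useful bounds on how $\tau$, $p$ and the admissible $\eps$ depend on the spacing.

We expect the probability in Theorem \ref{th:2} to tend to one. To prove this by our method, one would have to follow the process after a neck has opened. This calls for a version of Lemma \ref{lem:gen} on the other components of the set of scattering solutions, including those which pass through the invariant tubes of the Lyapunov orbits. One would also have to extend Lemma \ref{lem:rec} to larger regions. Validated enclosures of the kind developed in \cite{Ca} could be useful for the first of these tasks.

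\section{Appendix}

Here we prove Lemma \ref{lem:approx}.

\begin{proof}
(a) On a fixed complex neighborhood of the free trajectory, the analytic extensions of the mutual distances are bounded away from zero. Hence $F_j=O(\eps^2)$. Integrating (\ref{eq:G}) over a real time $O(1/\eps)$ gives the estimate in $C^0$. Cauchy estimates give it in $C^1$.

(b) By periodicity we may take $t_0=0$. By compactness it is enough to work in a small complex neighborhood of one point $\xi$. For bounded $Y$, formula (\ref{eq:q}) gives
\[
q_j-q_i=\eps e^{i(s+\lambda_i)}(x+iy+O(\eps)),
\]
where $x,y$ correspond to $(Y,b_{ij},\bar z_{ij}e^{i(s+\lambda_i)})$. Thus $F_j\to-m_i(x,y)/r^3$ and $F_i\to m_j(x,y)/r^3$, while the other forces are $O(\eps^2)$. So (\ref{eq:G}) converges to (\ref{eq:H}), with $\hat\lambda$, the barycenters of the pair and the other planets at rest. This proves the convergence on compact time intervals.

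We treat the sign $-$, the other case being symmetric. Choose $s_0$ so large that, on the real Hill solution, $Y(-s_0)/s_0$ is close to $\frac32b_{ij}^-$ and $(b,z)(-s_0)$ is close to $(b^-,z^-)$. Shrink the complex neighborhood so that this holds throughout it.

As long as $(b,z)$ stays near $(b^-,z^-)$ and $s_0\le|s|\le\delta/\eps$, the ratio $Y/|s|$ stays near the positive number $\frac32b^-_{ij}$. For small $\delta$ no other pair approaches a conjunction. The analytic extension of $|q_j-q_i|^2$ then equals $\eps^2Y^2$ times a factor close to $1$. Therefore all forces are $O(s^{-2}+\eps^2)$, and $(b,z)$ changes by $O(1/s_0+\eps)$. By continuity these bounds persist up to $|s|=\delta/\eps$. In particular $Y\ge c|s|$ on real solutions.

For every $s_1\ge s_0$, the same estimate shows that $(b,z)$ changes by $O(1/s_1+\eps)$ for $|s|\ge s_1$. Letting first $\eps\to0$ and then $s_1\to\infty$, we get $(b,z)(-\delta/\eps)\to(b^-,z^-)$. Integrating the last equation of (\ref{eq:G}) gives $\lambda(-\delta/\eps)\to\hat\lambda+\frac32\delta b^-$. The convergence is uniform on a fixed complex neighborhood, hence holds in $C^1$.
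\end{proof}

\begin{thebibliography}{99}
\bibitem{Ar} V. I. Arnold, \emph{Small denominators and problems of stability of motion in classical and celestial mechanics}, Russian Math. Surveys 18 (1963).
\bibitem{BDZ} A. Blumenthal, J. De Simoi, K. Zhang, \emph{Diffusion limit for a slow-fast standard map}, arXiv:1806.06398.
\bibitem{Ca} M. J. Capi\'nski, \emph{Lyapunov orbits at $L_2$ and transversal intersections of invariant manifolds in the Jupiter-Sun planar restricted circular three body problem}, arXiv:1109.1439.
\bibitem{CG1} M. J. Capi\'nski, M. Gidea, \emph{Arnold diffusion, quantitative estimates, and stochastic behavior in the three-body problem}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{CG2} M. J. Capi\'nski, M. Gidea, \emph{Arnold diffusion in the full three-body problem}, arXiv:2504.09273.
\bibitem{CWB} J. E. Chambers, G. W. Wetherill, A. P. Boss, \emph{The stability of multi-planet systems}, Icarus 119 (1996).
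\bibitem{CFG} A. Clarke, J. F\'ejoz, M. Guardia, \emph{Why are inner planets not inclined?}, arXiv:2210.11311.
\bibitem{Co} C. C. Conley, \emph{Low energy transit orbits in the restricted three-body problem}, SIAM J. Appl. Math. 16 (1968).
\bibitem{Do} D. Dolgopyat, \emph{Limit theorems for partially hyperbolic systems}, Trans. Amer. Math. Soc. 356 (2004).
\bibitem{DQT} M. Duncan, T. Quinn, S. Tremaine, \emph{The long-term evolution of orbits in the solar system: a mapping approach}, Icarus 82 (1989).
\bibitem{Fe} J. F\'ejoz, \emph{D\'emonstration du `th\'eor\`eme d'Arnold' sur la stabilit\'e du syst\`eme plan\'etaire (d'apr\`es Herman)}, Ergodic Theory Dynam. Systems 24 (2004).
\bibitem{Fo} S. R. Foguel, \emph{The Ergodic Theory of Markov Processes}, Van Nostrand, 1969.
\bibitem{Gl} B. Gladman, \emph{Dynamics of systems of two close planets}, Icarus 106 (1993).
\bibitem{GKMR} M. Guardia, V. Kaloshin, P. Mart\'in, P. Rold\'an, \emph{Stochastic behavior along mean motion resonances in the restricted planar 3-body problem}, arXiv:2603.19894.
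\bibitem{GPS} M. Guardia, J. Paradela, T. M. Seara, \emph{A degenerate Arnold diffusion mechanism in the restricted 3-body problem}, arXiv:2302.06973.
\bibitem{HP} M. H\'enon, J.-M. Petit, \emph{Series expansions for encounter-type solutions of Hill's problem}, Celestial Mech. 38 (1986).
\bibitem{MB} C. Marchal, G. Bozis, \emph{Hill stability and distance curves for the general three-body problem}, Celestial Mech. 26 (1982).
\bibitem{PPDJ} A. C. Petit, G. Pichierri, M. B. Davies, A. Johansen, \emph{The path to instability in compact multi-planetary systems}, Astron. Astrophys. 641 (2020).
\bibitem{Qu} A. C. Quillen, \emph{Three-body resonance overlap in closely spaced multiple-planet systems}, Mon. Not. R. Astron. Soc. 418 (2011).
\bibitem{SC} Ya. G. Sinai, N. I. Chernov, \emph{Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls}, Russian Math. Surveys 42 (1987).
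\bibitem{Wi} J. Wisdom, \emph{The resonance overlap criterion and the onset of stochastic behavior in the restricted three-body problem}, Astron. J. 85 (1980).
\end{thebibliography}

\end{document}
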